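\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\P{{\mathbb P}}\def\E{{\mathbb E}}
\def\l{\lambda}\def\k{\kappa}\def\eps{\varepsilon}
\def\EE{{\mathcal E}}\def\DD{{\mathcal D}}\def\FF{{\mathcal F}}\def\NN{{\mathcal N}}
\def\fa{{\mathfrak a}}\def\la{\langle}\def\ra{\rangle}
\def\Var{{\rm Var}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rmk}[theo]{Remark}
\newtheorem{df}[theo]{Definition}

\title{Steady states and fluctuation-dissipation theorems for a particle driven through an interacting lattice gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a tagged particle pulled by a small constant force $\l$ through a Kawasaki lattice gas in dimension $d\ge3$. The interaction and the reversible jump rates are arbitrary, of finite range, and the Gibbs measure satisfies the Dobrushin--Shlosman mixing condition. We prove that the gas seen from the particle converges to a steady state at speed $e^{-c\l^2t}$, that the particle obeys a law of large numbers and an invariance principle, and that the steady state, the velocity and the variance are analytic in $\l>0$. At a vanishing force we obtain the fluctuation-dissipation theorem for all local observables, the Einstein relation and the continuity of the variance. The proof uses no regeneration times. It shows that the force opens a spectral gap in a weighted space.
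\end{abstract}

\section{Introduction}

We consider a particle that is pulled through a gas of interacting particles by a constant force, of direction $u$ and small strength $\l$. When $\l=0$, the gas seen from the particle is at equilibrium and the particle is diffusive. When $\l>0$, the particle compresses the gas in front of it and leaves a wake behind. One expects that the gas settles in a steady state, that the particle acquires a velocity, and that both are given to first order in $\l$ by equilibrium correlations. Mathematical formulations of this picture go back to \cite{FGL} and \cite{LR}.

For a diffusion in a frozen medium with finite range of dependence, the Einstein relation was proved in \cite{GMP}. Mathieu and Piatnitski \cite{MP} then constructed the steady state and obtained the fluctuation-dissipation theorem and the continuity of the variance. See \cite{GGN} for random conductances and \cite{BX} for a rate of convergence. These works use regeneration times. When the medium evolves and has a spectral gap, perturbation theory applies instead \cite{KO}. Appendix A of \cite{MP} compares the two methods and leaves open how far the fluctuation-dissipation relations extend.

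An interacting gas escapes both methods. It has no spectral gap, because mass is conserved. No regeneration times are known for it, because the particle disturbs the gas and the interaction spreads the disturbance. The closest results concern the symmetric simple exclusion process, where the only interaction is the hard core. Landim, Olla and Volchan \cite{LOV} treated the nearest neighbour case on $\Z$. Loulakis \cite{Lou} proved the Einstein relation for $d\ge3$, in the form of matching upper and lower bounds on the mean displacement. The obstacle to the existence of a velocity is the lack of uniqueness of the invariant measure, see \cite{Wang}. Regeneration times were built in \cite{ASV} and \cite{HS} for walks that are driven by an exclusion process and do not act on it.

Here we carry out the whole programme of \cite{MP} for a general lattice gas. We assume no gradient condition, no monotonicity and no duality. We know of no earlier construction of the steady state, or of the velocity, in this setting.

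\medskip
Fix a translation invariant potential on $\{0,1\}^{\Z^d}$ of finite range $R\ge1$, including a chemical potential. Distances are taken in the sup norm. Let $H$ be the formal Hamiltonian and $\mu_V^\omega$ the Gibbs measure in the finite set $V$ with boundary condition $\omega$. We write $\omega^y$ for $\omega$ flipped at $y$, and $\omega^{xy}$ for $\omega$ with the values at $x$ and $y$ exchanged.

\medskip\noindent
{\bf Assumption 1.} $d\ge3$.

\medskip\noindent
{\bf Assumption 2.} There are $C,c>0$ such that, for all finite $A\subset V$, all $y\notin V$, all $\omega$ and all $f\ge0$ depending only on the sites of $A$,
$$|\mu_V^{\omega^y}(f)-\mu_V^{\omega}(f)|\le C|A|\,e^{-c\,{\rm dist}(y,A)}\,\mu_V^\omega(f).$$

\noindent
This is the complete analyticity condition of \cite{DS}. It holds at high temperature for every potential and at every density. It implies that the Gibbs measure is unique.

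\medskip\noindent
{\bf Assumption 3.} The occupation numbers at neighbouring sites $x,y$ are exchanged at a rate $c_{xy}(\eta)=c_{yx}(\eta)>0$. The rates are translation covariant, depend only on the sites within distance $R$ of $\{x,y\}$, and satisfy $c_{xy}(\eta)=c_{xy}(\eta^{xy})e^{H(\eta)-H(\eta^{xy})}$.

\medskip
The Ising lattice gas at high temperature with Metropolis rates is an example. We tag a particle that starts at the origin and denote its position by $X_t$. Given a unit vector $u\in\R^d$, we multiply the rate of its jumps by $z$ by the factor $e^{\l u\cdot z}$. The other particles feel no force.

The gas seen from the particle is a Markov process $\xi_t$ on $\Omega=\{0,1\}^{\Z^d_*}$, where $\Z^d_*=\Z^d\setminus\{0\}$ and $\xi(0)=1$ by convention. Its generator is
\begin{equation}\label{gen}
L_\l g=\sum_{\{x,y\}\subset\Z^d_*}c_{xy}(\xi)\big(g(\xi^{xy})-g(\xi)\big)+\sum_z e^{\l u\cdot z}r_z(\xi)\big(g(\tau_z\xi)-g(\xi)\big).
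\end{equation}
The first sum is over nearest neighbour bonds. In the second, $z$ runs over the $2d$ unit vectors of $\Z^d$, $r_z(\xi)=c_{0z}(\xi)(1-\xi(z))$ and $(\tau_z\xi)(x)=\xi^{0z}(x+z)$. Let $\mu$ be the Gibbs measure conditioned on having a particle at the origin. We denote by $\P^\l$ the law of the process started from $\mu$, and by $\E^\l$ the expectation.

The measure $\mu$ is reversible for $L_0$. Under $\P^0$, the particle satisfies the invariance principle with a positive definite covariance $\Sigma$, see \cite{KV}, \cite{DFGW}, \cite{Spohn}. Its local drift in a direction $a\in\R^d$ is
$$b_a=\sum_z(a\cdot z)\,r_z .$$
A function is {\it local} if it depends on finitely many sites. We set $A_f(t)=\int_0^tf(\xi_s)\,ds$ and borrow the following terminology from \cite{MP}.

\begin{df}
A probability measure $\nu_\l$ on $\Omega$ is a steady state if $t^{-1}A_f(t)\to\nu_\l(f)$, $\P^\l$-almost surely, for every local $f$.
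\end{df}

\begin{theo}\label{t_steady}
Under Assumptions 1--3 there are $\l_0,c>0$ such that the following holds for $0<\l<\l_0$.

(i) The steady state $\nu_\l$ exists. For every local $f$ there is $C_f$, independent of $\l$, such that
$$|\E^\l[f(\xi_t)]-\nu_\l(f)|\le C_f\,e^{-c\l^2t}\qquad\text{for all }t\ge0 .$$

(ii) There is a deterministic vector $\ell(\l)$ such that $X_t/t\to\ell(\l)$ almost surely. As $\eps\to0$, the process $(\eps X_{t/\eps^2}-\eps^{-1}t\,\ell(\l))_{t\ge0}$ converges in law to a Brownian motion, whose covariance we call $\Sigma_\l$.

(iii) The maps $\l\mapsto\nu_\l(f)$ for local $f$, $\l\mapsto\ell(\l)$ and $\l\mapsto\Sigma_\l$ are real analytic on $(0,\l_0)$.
\end{theo}

Thus any small force makes the relaxation exponential, although the equilibrium dynamics has no gap. The same effect was computed in \cite{LF} for the lattice Lorentz gas, to first order in the density of obstacles. The time scale $\l^{-2}$ is that of the regeneration times in \cite{MP}.

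The next two theorems describe the limit $\l\downarrow0$.

\begin{theo}[Fluctuation-dissipation theorem]\label{t_fdt}
For every local $f$,
$$\lim_{\l\downarrow0}\frac{\nu_\l(f)-\mu(f)}{\l}=-2\int_0^\infty\E^0\big[f(\xi_0)\,b_u(\xi_t)\big]\,dt .$$
\end{theo}

\begin{theo}[Einstein relation and continuity of variance]\label{t_ein}
As $\l\downarrow0$,
$$\l^{-1}\ell(\l)\to\Sigma u\qquad\text{and}\qquad\Sigma_\l\to\Sigma .$$
In particular, $\ell(\l)\ne0$ and $\Sigma_\l$ is positive definite for small $\l>0$.
\end{theo}

For centered $f$, the limit in Theorem \ref{t_fdt} equals $-2\la f,\chi_u\ra$, where $\chi_u$ is the corrector. This is the formula found in \cite{MP} for frozen media.

\medskip
Let us explain the proof. The expectation of an observable at time $t$, as a function of the initial configuration, depends mostly on sites that lie further and further ahead. We decompose each function according to the foremost and the rearmost layer of sites on which it depends. A foremost layer at distance $j$ ahead gets the weight $e^{-\k j}$, and a rearmost layer at distance $j$ behind gets the weight $e^{\k j}$. The resulting weight commutes with everything that happens near the particle.

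Three effects then compete. The motion of the particle decreases the weighted norm at a rate of order $\k\l$. Diffusion in the gas increases it at a rate at most $C\k^2$. Finally, $\mu$ is not invariant, and this costs a rate of order $\l^2$. An approximate corrector reduces the last cost to an arbitrarily small multiple of $\l^2$. When $\k$ is a small multiple of $\l$, the first effect wins and we get a spectral gap.

Several tools are borrowed. Exponential weights are classical for Schr\"odinger operators \cite{CT} and for travelling waves \cite{Sat}. The localization of conservative dynamics by martingales in space comes from \cite{JLQY}. The proof of Proposition \ref{p_quad} is a variant of Varadhan's argument on closed forms, see \cite{VY}. Limit theorems are deduced from the gap by the method of Nagaev \cite{Nag}.

\medskip
The paper is organized as follows. Section \ref{s_eq} contains the equilibrium estimates. In Section \ref{s_weight} we define the weight and prove the main inequality, Proposition \ref{p_coer}. Theorem \ref{t_steady} is proved in Section \ref{s_steady}, Theorem \ref{t_fdt} in Section \ref{s_fdt} and Theorem \ref{t_ein} in Section \ref{s_var}.

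\begin{rmk}{\rm
Our results are limited to small forces and to the mixing regime. They also leave out $d=2$, where the Hardy inequality (\ref{hardy}) is not available.}
\end{rmk}

\section{Homogenization at equilibrium}\label{s_eq}

We write $\la f,g\ra=\mu(fg)$, and $\|\cdot\|$ is the norm of $L^2(\mu)$. The constants $C,c>0$ depend only on the model and on $u$, unless they carry a subscript. Let $\FF_V$ be the $\sigma$-field generated by the sites of $V$, let $Q_N=[-N,N]^d\cap\Z^d_*$, and set $\partial_xg(\xi)=g(\xi^x)-g(\xi)$.

\subsection{The Dirichlet form and the corrector}

A {\it move} $m$ is either a bond $\{x,y\}\subset\Z^d_*$ or a unit vector $z$. For a bond we set $\tau_m\xi=\xi^{xy}$, $r_m=c_{xy}$, $\theta_m=0$ and $\bar m=m$. For a unit vector we set $\theta_z=u\cdot z$ and $\bar z=-z$. Let $T_mg=g\circ\tau_m$ and $\nabla_m=T_m-1$. Detailed balance and translation invariance give $(r_mT_m)^*=r_{\bar m}T_{\bar m}$ in $L^2(\mu)$. Hence
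\begin{equation}\label{adj}
L_\l=\sum_mr_me^{\l\theta_m}\nabla_m,\qquad L_\l^*=\sum_mr_m\big(e^{-\l\theta_m}T_m-e^{\l\theta_m}\big).
\end{equation}
By the standard construction \cite{Lig}, the process is Feller and $L_0$ is self-adjoint, with the local functions as a core. Its domain contains all {\it regular} functions, by which we mean continuous functions with $\sum_x\|\partial_xg\|_\infty<\infty$. The operator $L_\l-L_0$ is bounded. The Dirichlet form of $L_0$ is
$$\EE(g,h)=\frac12\sum_m\mu(r_m\nabla_mg\,\nabla_mh),\qquad \EE(g)=\EE(g,g).$$
We denote its domain by $\DD$ and set $\|g\|_\DD^2=\EE(g)+\|g\|^2$. We write $\EE^\circ$ for the contribution of the bonds to $\EE$.

Let $H^1$ be the completion of the local functions, modulo constants, for the norm $\EE^{1/2}$. Let $H^{-1}$ be its dual, with norm $\|f\|_{-1}=\sup\{\la f,g\ra:\,g\text{ local},\ \EE(g)\le1\}$. By reversibility,
\begin{equation}\label{bparts}
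\la b_a,g\ra=-\frac12\sum_z(a\cdot z)\,\mu(r_z\nabla_zg),
\end{equation}
so $b_a$ is centered and belongs to $H^{-1}$. The {\it corrector} is the element $\chi_a\in H^1$ such that $\EE(\chi_a,g)=\la b_a,g\ra$ for all local $g$. For local $\phi$ we have $\|b_a+L_0\phi\|_{-1}^2=\EE(\chi_a-\phi)$, which can be made arbitrarily small. The covariance at equilibrium is given by the classical formula (\cite{DFGW}, \cite{Spohn})
\begin{equation}\label{Sigma}
a\cdot\Sigma a'=\sum_z(a\cdot z)(a'\cdot z)\mu(r_z)-2\EE(\chi_a,\chi_{a'}).
\end{equation}
We also note, from (\ref{adj}), that for local $\phi$
\begin{equation}\label{expand}
L_\l^*(1-2\l\phi)=-2\l(b_u+L_0\phi)+\l^2V_{\l,\phi}.
\end{equation}
The function $V_{\l,\phi}$ is centered, because $L_\l1=0$. It is local, and its support and sup norm are bounded uniformly in $\l\le1$.

\subsection{A Hardy inequality}

Changing a bounded number of sites changes probabilities by a bounded factor. We call this {\it finite energy}. Let $S_Ng=\mu(g\,|\,\FF_{Q_N^c})$. We use three standard consequences of Assumption 2.

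\begin{itemize}
\item[(M1)] For every $V$, the operator $\mu(\cdot|\FF_V)$ resamples $V^c$ according to the Gibbs specification, and it maps local functions to regular ones. Conditional covariances of functions with supports of bounded diameter decay exponentially in the distance, uniformly in $V$ and in the conditioning. If $V^c$ and $V'^c$ are at distance larger than $R$, the two operators commute and their product is $\mu(\cdot|\FF_{V\cap V'})$.
\item[(M2)] If $f$ depends only on $Q_N$ and $M\ge2N$, then $\|S_Mf-\mu(f)\|_\infty\le Ce^{-cM}\mu(|f|)$. To see this, flip the boundary sites of $Q_M$ one at a time.
\item[(M3)] The Poincar\'e inequality for spin flips holds uniformly in the volume and in the boundary condition \cite{SZ}. Thus $\|g-S_Ng\|^2\le C\sum_{x\in Q_N}\|\partial_xg\|^2$, and $\Var(g)\le C\sum_x\|\partial_xg\|^2$.
\end{itemize}

The next statement is a form of the moving particle lemma of Spohn and Yau \cite{SY}. We recall the argument.

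\begin{lm}\label{l_move}
Let $\gamma$ be a nearest neighbour path in $\Z^d_*$ from $x$ to $y$ along which each coordinate is monotone. Then, for all $g\in L^2(\mu)$,
$$\|\partial_xg\|\le C\|\partial_yg\|+C\sum_{m\in\gamma}\|\nabla_mg\| .$$
\end{lm}

\begin{proof}
Write $\nabla_{xy}g=g(\xi^{xy})-g(\xi)$. A flip at $x$ is obtained from a flip at $y$ and an exchange of $x$ and $y$, performed in a suitable order. By finite energy it suffices to prove $\|\nabla_{xy}g\|\le C\sum_{m\in\gamma}\|\nabla_mg\|$. This is clear for paths of bounded length.

Otherwise choose sites $x=y_0,\dots,y_n=y$ on $\gamma$, consecutive ones being between $d(R+1)$ and $2d(R+1)$ steps apart. Given all the other sites, the variables $\xi(y_i)$ are independent, with parameters in a fixed finite subset of $(0,1)$. We claim that, for such a product measure,
$$\|\nabla_{y_iy_j}g\|\le C_q\sum_{i\le l<j}\|\nabla_{y_ly_{l+1}}g\|$$
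whenever the parameters strictly between $i$ and $j$ take at most $q$ values.

This is trivial for $q=0$. For $q\ge1$, pick one of the values. Let $i=i_0<\dots<i_p=j$ consist of $i$, $j$ and the indices between them that carry this value. Giving this value to $i$ and $j$ changes the norms by a bounded factor, and makes the measure exchangeable on these indices. The transposition $(i\,j)$ is a product of the transpositions $(i_l\,i_{l+1})$, each used at most twice. So $\|\nabla_{y_iy_j}g\|\le C\sum_l\|\nabla_{y_{i_l}y_{i_{l+1}}}g\|$, and the case $q-1$ applies to each term. This proves the claim.

We conclude by removing the conditioning with Minkowski's inequality, and applying the case of bounded length to each piece of $\gamma$.
\end{proof}

\begin{lm}\label{l_hardy}
For $g\in\DD$ and $N\ge1$,
\begin{equation}\label{hardy}
\|g-S_Ng\|^2\le CN^2\EE^\circ(g).
\end{equation}
If $g\in\DD$ depends only on the slab $\{|x_1|\le N\}$, then
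\begin{equation}\label{slabP}
\Var(g)\le CN^2\EE^\circ(g).
\end{equation}
\end{lm}

\begin{proof}
For (\ref{hardy}) we may take $g$ local. From $x$, run a random infinite path along which every $|x_i|$ is nondecreasing, the coordinate of each step being drawn from a P\'olya urn. After $n$ steps, the position is uniform among the $\binom{n+d-1}{d-1}$ possible ones. Since $\partial_yg=0$ for $y$ far away, Lemma \ref{l_move} gives
$$\|\partial_xg\|\le C\sum_{\text{bonds }m}(1+{\rm dist}(x,m))^{1-d}\,\|\nabla_mg\| .$$
Square this and sum over $x\in Q_N$. The bonds inside $Q_{2N}$ contribute at most $CN^2\EE^\circ(g)$, by Young's inequality. The other bonds contribute at most $CN^d\sum_{|y|\ge N}|y|^{2-2d}\,\EE^\circ(g)$, by Cauchy--Schwarz. This is also at most $CN^2\EE^\circ(g)$, because $d\ge3$. Now use (M3).

For (\ref{slabP}), join each site of the slab to its complement by a segment parallel to the first axis and directed away from $\{x_1=0\}$. The segments have length at most $N+1$, and each bond belongs to at most $N+1$ of them. Apply Lemma \ref{l_move} and (M3).
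\end{proof}

\begin{lm}\label{l_local}
Let $f$ be centered and depend only on $Q_N$. For $g\in\DD$,
\begin{align}
|\la f,g\ra|&\le CN\|f\|\,\EE^\circ(g)^{1/2},\label{lin}\\
|\mu(fg^2)|&\le CN\big(\|fg\|+\|f\|\|g\|\big)\,\EE(g)^{1/2}.\label{quad0}
\end{align}
In particular, all centered local functions belong to $H^{-1}$.
\end{lm}

\begin{proof}
Let $f_0=f$ and $f_j=S_{2^jN}f$ for $j\ge1$. By (M2), $\|f_j\|_\infty\le Ce^{-c2^j}\|f\|$ for $j\ge1$. Thus $f=\sum_{j\ge0}\phi_j$, where $\phi_j=f_j-f_{j+1}$ and $S_{2^{j+1}N}\phi_j=0$. With $g_j=S_{2^{j+1}N}g$, we have
$$\la\phi_j,g\ra=\la\phi_j,g-g_j\ra,\qquad\mu(\phi_jg^2)=\la\phi_j(g+g_j),g-g_j\ra .$$
Bound $\|g-g_j\|$ by (\ref{hardy}) and sum over $j$. For $j=0$ we use in addition that $\|fg_0\|^2=\mu(g_0^2\,S_{2N}f^2)\le C\|f\|^2\|g\|^2$, again by (M2).
\end{proof}

\subsection{Localization}

Let $V_j$ be one of the following families of subsets of $\Z^d_*$: the cubes $Q_j$, the slabs $\{|x_1|\le j\}$, the half-spaces $\{x_1\le j\}$ or the half-spaces $\{-x_1\le j\}$. Set $E_j=\mu(\cdot|\FF_{V_j})$. Fix $k\ge R+1$, and define the orthogonal projections $\Delta_k=E_k$ and $\Delta_j=E_j-E_{j-1}$ for $j>k$. Let
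$$U=\sum_{j\ge k}\cos(\vartheta_j)\Delta_j,\qquad\vartheta_j=\frac\pi2\min\Big\{\frac{j-k}k,1\Big\}.$$
Then $U$ is a self-adjoint contraction, $UE_k=E_k$ and $U=E_{2k}U$.

\begin{lm}\label{l_loc}
The following statements hold, with constants independent of $k$.

(i) If $g$ is regular and $\FF_{V_j}$-measurable, $j\ge k$, then $L_0g$ is $\FF_{V_{j+R+1}}$-measurable and $\|(1-E_j)L_0g\|\le C\EE(g)^{1/2}$.

(ii) For every bounded sequence $F$, the operator $\sum_jF_j\Delta_j$ is bounded on $\DD$, with norm at most $C\sup|F_j|$. Moreover $\EE(\Delta_jg,\Delta_lh)=0$ if $|j-l|>R+1$.

(iii) For $g\in\DD$, both $|\EE(Ug)-\EE(g,U^2g)|$ and $\EE(Ug)-\EE(g)$ are at most $Ck^{-2}\|g\|_\DD\|g-E_kg\|$.
\end{lm}

\begin{proof}
(i) The first assertion is read from (\ref{gen}). The $2d$ terms $r_z\nabla_zg$ have norm at most $C\EE(g)^{1/2}$. For a bond $m$, and given $\FF_{V_j}$, the function $r_m\nabla_mg$ depends only on sites within distance $R$ of $m$. By finite energy, its supremum over these sites is at most a constant times its conditional $L^2$ norm. So (M1) bounds the conditional variance of the sum over bonds by $C\sum_mE_j[(r_m\nabla_mg)^2]$. Take expectations.

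(ii) By density we may take $g$ and $h$ local. Then the $g_j=\Delta_jg$ are regular, and finitely many are nonzero. By (i), $\EE(g_j,\Delta_lh)=0$ if $l>j+R+1$, and
\begin{equation}\label{offdiag}
|\EE(g_j,g_l)|\le C\EE(g_j)^{1/2}\|g_l\|\qquad\text{for }l>j .
\end{equation}
Expanding $\EE(g)$, we get $\sum_j\EE(g_j)\le\EE(g)+C\|g\|(\sum_j\EE(g_j))^{1/2}$. Therefore
\begin{equation}\label{diag}
\sum_j\EE(g_j)\le C\|g\|_\DD^2 .
\end{equation}
Since $\EE(\sum_jF_jg_j)\le(2R+3)\sup|F_j|^2\sum_j\EE(g_j)$, the assertion follows.

(iii) We have
$$\EE(Ug)-\EE(g,U^2g)=-\sum_{j<l}(\cos\vartheta_j-\cos\vartheta_l)^2\,\EE(g_j,g_l).$$
Only the terms with $l-j\le R+1$ are nonzero, and in all of them $l>k$. So (\ref{offdiag}) and (\ref{diag}) give the first bound. The same bound holds for the operator $U'$ defined with $\sin$ in place of $\cos$. As $U^2+U'^2=1$, adding the two bounds controls $\EE(Ug)+\EE(U'g)-\EE(g)$.
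\end{proof}

\begin{cor}\label{c_slab}
Let $\Pi$ be the conditional expectation given the slab $\{|x_1|\le k\}$, where $k\ge R+1$. There is $C$, independent of $k$, such that for $g\in\DD$
$$\Var(g)\le C\|g-\Pi g\|^2+Ck^2\EE(g).$$
\end{cor}

\begin{proof}
We may assume that $g$ is centered. Then so is $Ug$, where $U$ is built from slabs. By (\ref{slabP}) and Lemma \ref{l_loc}(iii),
$$\|\Pi g\|^2\le\|Ug\|^2\le Ck^2\EE(Ug)\le Ck^2\EE(g)+C\|g\|_\DD\|g-\Pi g\| .$$
Add $\|g-\Pi g\|^2$ to both sides and use Young's inequality.
\end{proof}

\subsection{An $H^{-1}$ bound for densities}

We need to replace the factor $N\|f\|$ in (\ref{quad0}) with $\|f\|_{-1}$. This is possible to leading order in the energy.

\begin{prop}\label{p_quad}
There is $C_*$ with the following property. For every centered local $f$ and every $\delta>0$, there is $C_{f,\delta}$ such that
$$|\mu(fg^2)|\le(C_*\|f\|_{-1}+\delta)\,\|g\|\,\EE(g)^{1/2}+C_{f,\delta}\,\EE(g)\qquad\text{for all }g\in\DD .$$
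\end{prop}

\begin{proof}
Consider a sequence with $\|g_n\|=1$ and $0<\EE(g_n)\to0$. For local $\phi$, set
$$\Gamma_n(\phi)=\EE(g_n)^{-1/2}\big(\mu(\phi g_n^2)-\mu(\phi)\big).$$
By (\ref{quad0}), $\Gamma_n(\phi)$ is bounded for each $\phi$. In particular $\mu(\phi g_n^2)\to\mu(\phi)$. Along a subsequence, $\Gamma_n$ converges to a linear functional $\Gamma$ on local functions. We shall prove that $|\Gamma(f)|\le C_*\|f\|_{-1}$ for centered $f$, with $C_*$ independent of the sequence. This suffices, because if the proposition failed for all constants $C_{f,\delta}$, we would obtain such a sequence with $|\Gamma_n(f)|\ge C_*\|f\|_{-1}+\delta$.

Let $\psi_N$ be the function of $Q_N$ such that $\Gamma(\phi)=\la\psi_N,\phi\ra$ for all functions $\phi$ of $Q_N$. The sequence $(\psi_N)$ is a martingale. Since $\|\phi g_n\|\to\|\phi\|$, inequality (\ref{quad0}) gives $\|\psi_N\|\le CN$. Next, integration by parts and Cauchy--Schwarz yield
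$$|\mu(g_n^2L_0\phi)|=|\EE(g_n^2,\phi)|\le\big(2\EE(g_n)\big)^{1/2}\Big(\mu\big(g_n^2\sum_mr_m(\nabla_m\phi)^2\big)\Big)^{1/2}.$$
Hence
\begin{equation}\label{GL}
|\Gamma(L_0\phi)|\le2\,\EE(\phi)^{1/2}.
\end{equation}

We now apply Lemma \ref{l_loc} to cubes. For $N\ge R+1$,
$$\EE(\psi_N)=-\Gamma(L_0\psi_N)+\la\psi_{N+R+1},(1-E_N)L_0\psi_N\ra\le CN\,\EE(\psi_N)^{1/2}.$$
Thus $\|\psi_N\|_\DD\le CN$. Take $k\ge R+1$ so large that $f$ depends only on $Q_k$. Set $\psi=\psi_{3k}$ and $h=U\psi$. Then $\|h\|_\DD\le Ck$, so part (iii) of the lemma gives
$$\EE(h)\le\EE(\psi,Uh)+C,\qquad\EE(Uh)\le\EE(h)+C .$$
The function $L_0Uh$ depends only on $Q_{3k}$, whence $\EE(\psi,Uh)=-\Gamma(L_0Uh)$. By (\ref{GL}), $\EE(h)\le2(\EE(h)+C)^{1/2}+C$. So $\EE(h)\le C_*^2$, for a constant $C_*$ that depends only on the model. Finally $Uf=f$, and therefore $|\Gamma(f)|=|\la h,f\ra|\le C_*\|f\|_{-1}$.
\end{proof}

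\section{The weighted generator}\label{s_weight}

\subsection{The weight}

Since $\Sigma u\ne0$, we may relabel and reorient the axes so that
$$v:=e_1\cdot\Sigma u>0 .$$
Let $E_j^\pm$ be the conditional expectation given the half-space $\{\pm x_1\le j\}$. Fix $k\ge R+2$, to be chosen in Proposition \ref{p_coer}, and define
$$\NN^\pm=\sum_{j\ge k}(1-E_j^\pm),\qquad\Phi=\NN^--\NN^+,\qquad W=e^{\k\Phi}.$$
The operator $\NN^+$ measures how far beyond the layer $k$ a function depends on the sites ahead, and $\NN^-$ does the same behind. By (M1), all the $E_j^\pm$ with $j\ge k-1$ commute. So $\Phi$ is self-adjoint with integer spectrum. A local function has finitely many spectral components, and they are regular. Multiplication by a function of $Q_{k-1}$ commutes with $\Phi$, and $W$ fixes such functions.

The Gibbs specification is translation covariant. So for $j\ge k$ we have $E_j^+T_{e_1}=T_{e_1}E_{j-1}^+$ and $E_j^-T_{e_1}=T_{e_1}E_{j+1}^-$. Summing over $j$ gives
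\begin{equation}\label{comm}
[\Phi,T_{e_1}]=-T_{e_1}B,\qquad B=(1-E^+_{k-1})+(1-E_k^-).
\end{equation}
The $T_z$ with $z_1=0$ commute with $\Phi$, and so do the exchanges inside $Q_{k-R-1}$. Let $\Pi=E_k^+E_k^-$, which is the projection of Corollary \ref{c_slab}. Then
\begin{equation}\label{Bpos}
B\ge1-\Pi .
\end{equation}

The operator $W$ is unbounded, so we define $WL_\l W^{-1}$ through its form. Let $\l\le1$, and let $\fa(g,h)=-\la g,L_\l h\ra$, extended to a bilinear form on the complexification of $\DD$. By Lemma \ref{l_loc}(ii), the operators $e^{is\Phi}$, $s\in\R$, are uniformly bounded on $\DD$. The same lemma, and (\ref{comm}) for the terms $r_zT_z$, show that $\fa$ does not couple spectral subspaces of $\Phi$ whose eigenvalues differ by more than $2R+2$. Hence
$$\fa(e^{is\Phi}g,e^{-is\Phi}h)=\sum_{|j|\le2R+2}e^{isj}\fa^j(g,h),\qquad|\fa^j(g,h)|\le C\|g\|_\DD\|h\|_\DD,$$
where $C$ does not depend on $k$. For complex $\k$, we set
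$$\fa_\k=\sum_{|j|\le2R+2}e^{\k j}\fa^j .$$

For small $|\k|$, these forms are closed and sectorial, and they depend holomorphically on $\k$. The associated operators $-\tilde L$ therefore generate holomorphic semigroups $\tilde P_t=e^{t\tilde L}$, which depend holomorphically on $\k$ (\cite{Kato}, Sections VII.4 and IX.2). For imaginary $\k$, $W$ is unitary and $\tilde L=WL_\l W^{-1}$. By analytic continuation, for local $\phi$ and $g\in\DD$,
\begin{equation}\label{conj}
\fa_\k(g,W\phi)=-\la g,WL_\l\phi\ra,\qquad\fa_\k(W^{-1}\phi,g)=-\la W^{-1}L_\l^*\phi,g\ra,
\end{equation}
\begin{equation}\label{conjP}
\E^\l[\phi(\xi_t)]=\mu(\tilde P_tW\phi).
\end{equation}
In particular $\tilde L1=0$.

Let $M$ be a finite sum of operators $\phi$ and $\phi T_z$, with $\phi$ local. It also couples only spectral subspaces at bounded distance. So $\tilde M=WMW^{-1}$ is a bounded operator, entire in $\k$, and $\tilde M=M+O(\k)$ in norm.

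\subsection{Coercivity}

\begin{prop}\label{p_coer}
There exist $\epsilon,c,\l_0>0$, an integer $k$ and a centered local function $\chi$ with the following property. Let $0<\l<\l_0$, $\k=\epsilon\l$ and $J=1-2\l\chi$. Then $\frac12\le J\le2$, and
$$\fa_\k(Jg,g)\ge\frac12\EE(g)+c\l^2\|g\|^2\qquad\text{for all real }g\in\DD\text{ with }\mu(Jg)=0 .$$
\end{prop}

\begin{proof}
The small constants $\epsilon,\delta\in(0,1)$ will be chosen at the end. Take a centered local $\chi$ such that $\|b_u+L_0\chi\|_{-1}\le\delta$. Define
$$\omega_m=\theta_m+\nabla_m\chi,\qquad G=r_{e_1}\omega_{e_1}T_{e_1},\qquad\varphi=G^*1 .$$
Since $T_{\bar m}\omega_m=-\omega_{\bar m}$, we have $G^*=-r_{-e_1}\omega_{-e_1}T_{-e_1}=\varphi T_{-e_1}$. By (\ref{bparts}),
$$2\mu(\varphi)=\sum_zz_1\,\mu(r_z\omega_z)=\sum_zz_1(u\cdot z)\mu(r_z)-2\la b_{e_1},\chi\ra .$$
By (\ref{Sigma}), this differs from $v$ by at most $C\delta$. We take $\delta$ so small that $\mu(\varphi)\ge v/4$.

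Choose $N$ so large that $\chi$, $L_\l^*J$ and all the functions $r_m\omega_m$ depend only on $Q_N$, and that all the bonds with $\nabla_m\chi\not\equiv0$ lie in $Q_N$. By (M2), we may also require $S_N\varphi\ge v/8$. Set $k=N+R+2$.

In the rest of the proof, $C$ and $c_1$ do not depend on $\epsilon$, $\delta$, $\chi$ or $k$, while $C_\chi$ may depend on all of them. The parameter $\l$ is small in terms of these quantities. By density we may assume that $g$ is local. We normalize $\|g\|=1$ and write $s=\EE(g)^{1/2}$. Since $\|Jg\|_\DD\le2\|g\|_\DD$, Taylor's formula gives
\begin{equation}\label{taylor}
\fa_\k(Jg,g)\ge\fa(Jg,g)+\k D-C\k^2(1+s^2),\qquad D=-\la Jg,[\Phi,L_\l]g\ra .
\end{equation}

\medskip\noindent{\it Step 1: the term of order zero.} The formula for $L_\l(g^2)$ yields
$$\fa(Jg,g)=\frac12\sum_m\mu\big(Jr_me^{\l\theta_m}(\nabla_mg)^2\big)-\frac12\mu(g^2L_\l^*J).$$
The first term is at least $(1-C_\chi\l)s^2$. In the second we insert (\ref{expand}). We apply Proposition \ref{p_quad} to $b_u+L_0\chi$, and (\ref{quad0}) to $V_{\l,\chi}$. This gives
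\begin{equation}\label{step1}
\fa(Jg,g)\ge s^2-C\delta\l s-C_\chi(\l s^2+\l^2s).
\end{equation}

\medskip\noindent{\it Step 2: the term of order one.} Let $K=JL_\l-L_\l^*J$, an antisymmetric operator. As $J$ commutes with $\Phi$,
$$D=-\la\Phi g,Kg\ra=-\tfrac12\la g,[\Phi,K]g\ra .$$
By (\ref{adj}),
$$K=\sum_mr_m\big(Je^{\l\theta_m}-(T_mJ)e^{-\l\theta_m}\big)T_m=\sum_mr_m\big(2\l\omega_m+O(\l^2)\big)T_m .$$
This is a finite sum, whose coefficients depend only on $Q_{k-1}$. All its terms commute with $\Phi$, except those with $m=\pm e_1$. These two terms add up to $2\l(G-G^*)+O(\l^2)$. Using (\ref{comm}) and $[\Phi,G]^*=-[\Phi,G^*]$, we get
$$D\ge2\l\la G^*g,Bg\ra-C_\chi\l^2 .$$
Moreover $\|G^*g-\varphi g\|=\|\varphi\nabla_{-e_1}g\|\le C_\chi s$.

Let $P$ be one of the two projections $1-E^+_{k-1}$ and $1-E^-_k$ whose sum is $B$. It commutes with $\varphi$ and with $S_N$. Set $\bar g=S_Ng$. Then $P\bar g$ does not depend on the sites of $Q_N$, and so
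$$\la\varphi\bar g,P\bar g\ra=\mu\big((S_N\varphi)(P\bar g)^2\big)\ge\frac v8\|P\bar g\|^2 .$$
By (\ref{hardy}), $\|g-\bar g\|\le C_\chi s$. Together with (\ref{Bpos}), this shows that
$$\la G^*g,Bg\ra\ge\frac v8\|g-\Pi g\|^2-C_\chi s .$$
The condition $\mu(Jg)=0$ implies $|\mu(g)|\le C_\chi\l$, hence $\Var(g)\ge\frac12$. By Corollary \ref{c_slab}, whose first constant does not depend on $k$, there is $c_1>0$ such that
\begin{equation}\label{step2}
D\ge c_1\l-C_\chi(\l s+\l s^2+\l^2).
\end{equation}

\medskip\noindent{\it Step 3: choice of the parameters.} Insert (\ref{step1}) and (\ref{step2}) in (\ref{taylor}). With $\k=\epsilon\l$, Young's inequality gives
$$\fa_\k(Jg,g)\ge\Big(\frac34-C_\chi\l\Big)s^2+\l^2\big(c_1\epsilon-C\epsilon^2-C\delta^2-C_\chi\l\big).$$
First choose $\epsilon$ with $C\epsilon^2\le c_1\epsilon/4$. Then choose $\delta$ with $C\delta^2\le c_1\epsilon/4$, which fixes $\chi$ and $k$. Finally take $\l_0$ small enough.
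\end{proof}

From now on $\epsilon$, $\chi$ and $k$ are fixed, and the constants may depend on them. Unless otherwise stated, $\k=\epsilon\l$.

\section{Construction of steady states}\label{s_steady}

\subsection{The spectral gap}

\begin{theo}\label{t_gap}
For $0<\l<\l_0$ there is $\rho_\l\in\DD$, with $\mu(\rho_\l)=1$, $\|\rho_\l\|\le C$ and $\tilde L^*\rho_\l=0$, such that
$$\|\tilde P_th-\la\rho_\l,h\ra\|\le Ce^{-c\l^2t}\|h\|\qquad\text{for all }h\in L^2(\mu),\ t\ge0 .$$
\end{theo}

\begin{proof}
Take $h$ real. Let $m_t=\mu(J\tilde P_th)$ and $g_t=\tilde P_th-m_t$. Since $\mu(J)=1$, we have $\mu(Jg_t)=0$. Since $\tilde L1=0$, Proposition \ref{p_coer} gives, for $t>0$,
$$\frac d{dt}\mu(Jg_t^2)=-2\fa_\k(Jg_t,g_t)\le-\EE(g_t)-c\l^2\mu(Jg_t^2).$$
Therefore
$$e^{c\l^2t}\|g_t\|^2+\int_0^te^{c\l^2s}\EE(g_s)\,ds\le C\|h\|^2 .$$
The weight fixes $J$ and $L_\l^*J$, so (\ref{conj}) gives $m_t'=\la L_\l^*J,g_t\ra$. By (\ref{expand}) and (\ref{lin}), $|m_t'|\le C\l\,\EE(g_t)^{1/2}$. By Cauchy--Schwarz,
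$$\int_t^\infty|m_s'|\,ds\le Ce^{-c\l^2t/2}\|h\| .$$
Thus $m_t$ converges to a bounded linear functional of $h$, which we write $\la\rho_\l,h\ra$, and the estimate follows. This functional is invariant under $\tilde P_t$. Hence $\rho_\l$ lies in the kernel of $\tilde L^*$, and in particular in $\DD$.
\end{proof}

\subsection{Proof of Theorem \ref{t_steady}}

For local $f$, define
\begin{equation}\label{nu}
\nu_\l(f)=\la\rho_\l,Wf\ra .
\end{equation}
The norm $\|Wf\|$ is bounded uniformly in $\l$. So (\ref{conjP}) and Theorem \ref{t_gap} give the estimate in (i). As $\Omega$ is compact, the law of $\xi_t$ converges weakly to a probability measure, which extends $\nu_\l$. It is invariant, by the Feller property.

Now fix $\l_1\in(0,\l_0)$ and a local $f$, and freeze $\k=\epsilon\l_1$. For $(\l,p,q)\in\mathbb C\times\mathbb C^d\times\mathbb C$, let
$$L_{\l,p,q}=L_\l+\sum_zr_ze^{\l u\cdot z}(e^{p\cdot z}-1)T_z+qf .$$
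The conjugate $\tilde L_{\l,p,q}$ of this operator by $W$ is a bounded holomorphic perturbation of $\tilde L_{\l_1,0,0}$. By Theorem \ref{t_gap}, $1$ is a simple eigenvalue of $\tilde P_1$ at $\l=\l_1$, and the rest of the spectrum lies in a disc of smaller radius. We apply analytic perturbation theory (\cite{Kato}, Section VII.1). In a complex neighbourhood of $(\l_1,0,0)$, it provides a holomorphic function $\Lambda$, a holomorphic family of rank one projections $\mathsf P$ and a constant $c'>0$ such that
\begin{equation}\label{pert}
e^{t\tilde L_{\l,p,q}}=e^{t\Lambda(\l,p,q)}\big(\mathsf P_{\l,p,q}+O(e^{-c't})\big)
\end{equation}
in operator norm. At $p=0$, $q=0$, we have $\Lambda=0$ and $\mathsf P1=1$. For real $\l$, the Feynman--Kac formula and the continuation argument that gave (\ref{conjP}) yield
\begin{equation}\label{FK}
\E^\l\big[e^{p\cdot X_t+qA_f(t)}\big]=\mu\big(e^{t\tilde L_{\l,p,q}}1\big).
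\end{equation}
The joint transform of the increments over successive time intervals is likewise given by a product of such semigroups.

Set $\ell(\l)=\nabla_p\Lambda(\l,0,0)$ and $\Sigma_\l=\nabla_p^2\Lambda(\l,0,0)$. Differentiate (\ref{FK}) at $p=0$, $q=0$, divide by $t$ and let $t\to\infty$. We obtain
\begin{equation}\label{ell}
\partial_q\Lambda(\l,0,0)=\nu_\l(f),\qquad\ell(\l)=\sum_zz\,e^{\l u\cdot z}\nu_\l(r_z).
\end{equation}
Similarly $\Sigma_\l=\lim t^{-1}{\rm Cov}(X_t)$. So these quantities do not depend on $\l_1$, and (iii) follows.

By (\ref{pert}), (\ref{FK}) and the exponential Chebyshev inequality, the probability that $(X_t,A_f(t))/t$ lies at distance more than $\delta>0$ from $(\ell(\l),\nu_\l(f))$ decays exponentially in $t$. The Borel--Cantelli lemma gives almost sure convergence along integer times. It extends to all times, since $f$ and the jump rates of $X$ are bounded. This completes (i) and proves the law of large numbers.

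Finally, take $q=0$ and $p=i\eps a_j$ on the $j$-th time interval in the product formula. By (\ref{pert}), the finite dimensional distributions in (ii) converge to those of a Brownian motion with covariance $\Sigma_\l$. The same formula shows that $\E^\l\exp(p\cdot(X_{s+t}-X_s-t\ell(\l)))$ is bounded, uniformly in $s\ge0$, $t\ge1$ and $|p|\le c_\l t^{-1/2}$. Hence
$$\E^\l|X_{s+t}-X_s-t\ell(\l)|^4\le C_\l t^2\qquad\text{for }t\ge1 .$$
Kolmogorov's criterion gives the tightness of the process interpolated between integer times. The interpolation error is negligible, because the jump rates are bounded. \qed

\section{Fluctuation dissipation theorem}\label{s_fdt}

We use the norm
$$|g|_\l^2=\EE(g)+\l^2\|g\|^2 .$$
By the product rule, $|Jg|_\l$ and $|g|_\l$ are equivalent, uniformly in $\l$. Proposition \ref{p_coer} says that
\begin{equation}\label{coer}
|g|_\l^2\le C\,\fa_\k(Jg,g)\qquad\text{if }\mu(Jg)=0 .
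\end{equation}

Let $O_*(\l)$ denote any family $\l F_\l$ such that the $F_\l$ are centered and stay in a bounded subset of a fixed finite dimensional subspace of $L^2(\mu)$. For instance, $W^{\pm1}f=f+O_*(\l)$ for every local $f$. As $\l\to0$, we have
\begin{equation}\label{negl}
|\la O_*(\l),g\ra|\le o(1)\,|g|_\l,\qquad\text{uniformly in }g\in\DD .
\end{equation}
Indeed, approximate a basis of the subspace by centered local functions, with an error $\delta$ in $L^2(\mu)$. By (\ref{lin}), the left-hand side is then at most $C\delta\l\|g\|+C_\delta\l\,\EE(g)^{1/2}$.

\begin{lm}\label{l_rho}
For every centered local $\phi$,
$$\limsup_{\l\downarrow0}\ \l^{-1}\big|\rho_\l-W^{-1}(1-2\l\phi)\big|_\l\le C\|b_u+L_0\phi\|_{-1}.$$
In particular, $\EE(\rho_\l)\le C\l^2$ for small $\l$, and $\|\rho_\l-1\|\to0$.
\end{lm}

\begin{proof}
Write $\rho_\l-W^{-1}(1-2\l\phi)=Jg$, so that $\mu(Jg)=0$. Since $\tilde L^*\rho_\l=0$, the identities (\ref{conj}) and (\ref{expand}) give
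$$\fa_\k(Jg,g)=\la W^{-1}L_\l^*(1-2\l\phi),g\ra=-2\l\,\la b_u+L_0\phi+O_*(\l),g\ra .$$
The first assertion follows from (\ref{coer}) and (\ref{negl}). Taking $\phi=0$ bounds $\EE(\rho_\l)$. For general $\phi$ we get $\limsup\|\rho_\l-1\|\le C\|b_u+L_0\phi\|_{-1}$, and the right-hand side can be made arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_fdt}]
We may assume that $f$ is centered. Let $\phi$ be centered and local, and set $\psi=\rho_\l-W^{-1}(1-2\l\phi)$. By (\ref{nu}),
$$\nu_\l(f)=-2\l\la\phi,f\ra+\la\psi,f+O_*(\l)\ra .$$
Lemma \ref{l_rho} and (\ref{negl}) imply
$$\limsup_{\l\downarrow0}\big|\l^{-1}\nu_\l(f)+2\la\phi,f\ra\big|\le C\|f\|_{-1}\|b_u+L_0\phi\|_{-1}.$$
Letting $\phi$ tend to $\chi_u$ in $H^1$, we obtain
\begin{equation}\label{deriv}
\lim_{\l\downarrow0}\l^{-1}\nu_\l(f)=-2\la f,\chi_u\ra .
\end{equation}
Both $f$ and $b_u$ belong to $H^{-1}$. By the spectral theorem, $\la f,\chi_u\ra=\int_0^\infty\la f,e^{tL_0}b_u\ra\,dt$, and the integral converges absolutely.
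\end{proof}

\begin{rmk}{\rm
The steady state is also continuous in a stronger sense. If a local $f$ depends only on the half-space $\{x_1\ge-n\}$, then $\|Wf\|\le e^{\k n}\|f\|$. Thus (\ref{nu}) shows that $\nu_\l$ has a square integrable density with respect to $\mu$ on each such half-space. By Lemma \ref{l_rho}, for every fixed $K$, its density on $\{x_1\ge-K/\l\}$ tends to $1$ in $L^2(\mu)$.}
\end{rmk}

\section{Einstein relation and continuity of variance}\label{s_var}

This section contains the proof of Theorem \ref{t_ein}. Fix $a\in\R^d$.

\subsection{Einstein relation}

By (\ref{ell}),
$$a\cdot\ell(\l)=\nu_\l(b_a)+\l\sum_z(a\cdot z)(u\cdot z)\nu_\l(r_z)+O(\l^2).$$
By Theorem \ref{t_fdt}, $\nu_\l(r_z)\to\mu(r_z)$. By (\ref{deriv}), $\l^{-1}\nu_\l(b_a)\to-2\EE(\chi_a,\chi_u)$. Comparing with (\ref{Sigma}), we conclude that $\l^{-1}a\cdot\ell(\l)\to a\cdot\Sigma u$.

\subsection{Continuity of variance}

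Let $\ell_a=a\cdot\ell(\l)$ and $M_j=\sum_zr_ze^{\l u\cdot z}(a\cdot z)^jT_z$ for $j=1,2$. Consider the eigenvalue equation of $\tilde L_{\l,sa,0}$ associated with $\Lambda(\l,sa,0)$, with an eigenvector that is analytic in $s$ and equals $1$ at $s=0$. Let $w$ be the derivative of this eigenvector at $s=0$. Differentiating the equation once gives
$$-\tilde Lw=WM_11-\ell_a .$$
Differentiating it twice and pairing with $\rho_\l$ gives
\begin{equation}\label{second}
a\cdot\Sigma_\l a=\nu_\l(M_21)+2\la\rho_\l,(\tilde M_1-\ell_a)w\ra .
\end{equation}
Both relations are unchanged if a constant is added to $w$, because $\nu_\l(M_11)=\ell_a$.

Let $\phi$ be local and set $\delta=\|b_a+L_0\phi\|_{-1}$. Write $w=W\phi+g$, and choose the constant so that $\mu(Jg)=0$. Constants do not contribute when paired with $Jg$, so (\ref{conj}) yields
$$\fa_\k(Jg,g)=\la Jg,W(M_11+L_\l\phi)\ra=\la Jg,b_a+L_0\phi+O_*(\l)\ra .$$
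By (\ref{coer}) and (\ref{negl}),
\begin{equation}\label{gsmall}
\limsup_{\l\downarrow0}|g|_\l\le C\delta .
\end{equation}
Formula (\ref{second}) now reads
$$a\cdot\Sigma_\l a=\nu_\l(M_21)+2\nu_\l(M_1\phi-\ell_a\phi)+2\la\rho_\l,(\tilde M_1-\ell_a)g\ra .$$
By Theorem \ref{t_fdt} and (\ref{bparts}), the sum of the first two terms converges to
$$\sum_z(a\cdot z)^2\mu(r_z)-2\la b_a,\phi\ra .$$
By (\ref{Sigma}), this differs from $a\cdot\Sigma a$ by at most $C\delta$.

It remains to bound the last term. We have $|\ell_a|\le C\l$, and
$$\tilde M_1g=b_ag+\sum_z(a\cdot z)r_z\nabla_zg+O(\l\|g\|)\qquad\text{in }L^2(\mu).$$
Hence $\la\rho_\l,(\tilde M_1-\ell_a)g\ra=\mu(b_a\rho_\l g)+O(|g|_\l)$. By (\ref{bparts}), the product rule and Lemma \ref{l_rho},
$$|\mu(b_a\rho_\l g)|\le C\|\rho_\l\|\,\EE(g)^{1/2}+C\EE(\rho_\l)^{1/2}\|g\|\le C|g|_\l .$$
With (\ref{gsmall}), we obtain $\limsup|a\cdot\Sigma_\l a-a\cdot\Sigma a|\le C\delta$. Since $\delta$ can be made arbitrarily small, $\Sigma_\l\to\Sigma$. \qed

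\begin{thebibliography}{99}

\bibitem{ASV} Avena, L., dos Santos, R., V\"ollering, F. (2013)\\
Transient random walk in symmetric exclusion: limit theorems and an Einstein relation. {\em ALEA} {\bf 10}, 693--709.

\bibitem{BX} Bou-Rabee, A., Xu, R. (2026)\\
Quantitative Einstein relation for reversible diffusions in a random environment. arXiv:2605.26082.

\bibitem{CT} Combes, J.M., Thomas, L. (1973)\\
Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. {\em Comm. Math. Phys.} {\bf 34}, 251--270.

\bibitem{DFGW} De Masi, A., Ferrari, P., Goldstein, S., Wick, W.D. (1989)\\
An invariance principle for reversible Markov processes. Applications to random motions in random environments. {\em J. Stat. Phys.} {\bf 55}, 787--855.

\bibitem{DS} Dobrushin, R.L., Shlosman, S.B. (1987)\\
Completely analytical interactions: constructive description. {\em J. Stat. Phys.} {\bf 46}, 983--1014.

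\bibitem{FGL} Ferrari, P., Goldstein, S., Lebowitz, J.L. (1985)\\
Diffusion, mobility and the Einstein relation. In {\em Statistical physics and dynamical systems}, Birkh\"auser, 405--441.

\bibitem{GGN} Gantert, N., Guo, X., Nagel, J. (2017)\\
Einstein relation and steady states for the random conductance model. {\em Ann. Probab.} {\bf 45}, 2533--2567.

\bibitem{GMP} Gantert, N., Mathieu, P., Piatnitski, A. (2012)\\
Einstein relation for reversible diffusions in a random environment. {\em Comm. Pure Appl. Math.} {\bf 65}, 187--228.

\bibitem{HS} Huveneers, F., Simenhaus, F. (2015)\\
Random walk driven by the simple exclusion process. {\em Electron. J. Probab.} {\bf 20}, no. 105.

\bibitem{JLQY} Janvresse, E., Landim, C., Quastel, J., Yau, H.T. (1999)\\
Relaxation to equilibrium of conservative dynamics I: zero-range processes. {\em Ann. Probab.} {\bf 27}, 325--360.

\bibitem{Kato} Kato, T. (1976)\\
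{\em Perturbation theory for linear operators.} Second edition, Springer.

\bibitem{KV} Kipnis, C., Varadhan, S.R.S. (1986)\\
Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. {\em Comm. Math. Phys.} {\bf 104}, 1--19.

\bibitem{KO} Komorowski, T., Olla, S. (2005)\\
On mobility and Einstein relation for tracers in time-mixing random environments. {\em J. Stat. Phys.} {\bf 118}, 407--435.

\bibitem{LOV} Landim, C., Olla, S., Volchan, S.B. (1998)\\
Driven tracer particle in one dimensional symmetric simple exclusion. {\em Comm. Math. Phys.} {\bf 192}, 287--307.

\bibitem{LR} Lebowitz, J.L., Rost, H. (1994)\\
The Einstein relation for the displacement of a test particle in a random environment. {\em Stochastic Process. Appl.} {\bf 54}, 183--196.

\bibitem{LF} Leitmann, S., Franosch, T. (2013)\\
Nonlinear response in the driven lattice Lorentz gas. {\em Phys. Rev. Lett.} {\bf 111}, 190603.

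\bibitem{Lig} Liggett, T.M. (1985)\\
{\em Interacting particle systems.} Springer.

\bibitem{Lou} Loulakis, M. (2002)\\
Einstein relation for a tagged particle in simple exclusion processes. {\em Comm. Math. Phys.} {\bf 229}, 347--367.

\bibitem{MP} Mathieu, P., Piatnitski, A. (2018)\\
Steady states, fluctuation-dissipation theorems and homogenization for reversible diffusions in a random environment. {\em Arch. Ration. Mech. Anal.} {\bf 230}, 277--320; arXiv:1601.02944.

\bibitem{Nag} Nagaev, S.V. (1957)\\
Some limit theorems for stationary Markov chains. {\em Theory Probab. Appl.} {\bf 2}, 378--406.

\bibitem{Sat} Sattinger, D.H. (1976)\\
On the stability of waves of nonlinear parabolic systems. {\em Adv. Math.} {\bf 22}, 312--355.

\bibitem{Spohn} Spohn, H. (1990)\\
Tracer diffusion in lattice gases. {\em J. Stat. Phys.} {\bf 59}, 1227--1239.

\bibitem{SY} Spohn, H., Yau, H.T. (1995)\\
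Bulk diffusivity of lattice gases close to criticality. {\em J. Stat. Phys.} {\bf 79}, 231--241.

\bibitem{SZ} Stroock, D.W., Zegarli\'nski, B. (1992)\\
The logarithmic Sobolev inequality for discrete spin systems on a lattice. {\em Comm. Math. Phys.} {\bf 149}, 175--193.

\bibitem{VY} Varadhan, S.R.S., Yau, H.T. (1997)\\
Diffusive limit of lattice gas with mixing conditions. {\em Asian J. Math.} {\bf 1}, 623--678.

\bibitem{Wang} Wang, Z. (2017)\\
A driven tagged particle in asymmetric exclusion processes. arXiv:1709.06584.

\end{thebibliography}
\end{document}
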